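\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega_\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ca}{C^{1,\alpha}}

\title{Justification of the Lake Equations in a Basin\\ whose Depth Vanishes at the Shore}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We study the three-dimensional incompressible Euler equations under a rigid lid, in a bounded basin of aspect ratio $\ep$ whose depth vanishes like a power $a\ge1$ of the distance to the shore. We prove that, for small $\ep$, classical solutions exist on any time interval on which the corresponding solution of the lake equations is regular, and that they converge to it at the optimal rate. The proof rests on a Schauder estimate for the div-curl system which holds up to the shoreline, with a constant independent of $\ep$.
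\end{abstract}

\section{Introduction}

In this paper we derive the lake equations from the three-dimensional Euler equations for a basin with a shore. The depth of the basin is $\ep b$, where $b$ vanishes like the $a$-th power of the distance to the shoreline and $a\ge1$. The case $a=1$ is that of an ordinary sloping beach. We also show that, for large data with bounded potential vorticity, the lifespan of the three-dimensional flow tends to infinity as $\ep\to0$.

The lake equations describe the horizontal velocity of a shallow ideal fluid over an uneven bottom; see \cite{G,CHL} for formal derivations. When the depth is bounded below, Levermore, Oliver and Titi \cite{LOT} proved that they are globally well posed. Oliver \cite{O} obtained them rigorously from the rigid lid Euler equations in a horizontally periodic basin, by estimates in $H^m$, $m\ge3$. See also \cite{MRR} for the Euler equations in thin domains, and \cite{BM2} for a derivation from the shallow water system.

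The theory for vanishing depth was initiated by Bresch and M\'etivier \cite{BM}, who proved existence and uniqueness for bounded potential vorticity. Lacave, Nguyen and Pausader \cite{LNP} treated islands and rough lakes. More recently, Al Taki and Lacave \cite{AL} constructed global classical solutions whose vorticity is supported away from the shore. These works take the two-dimensional model as given. To our knowledge, its derivation from the rigid lid Euler equations in the presence of a shore has remained open. The fluid domain then has an edge of opening $O(\ep)$, or a cusp, along the whole shoreline, so that the theory of the Euler equations in smooth domains does not apply even for fixed $\ep$. For related studies we refer to \cite{EJ} on domains with corners, and to \cite{LM,P} on shorelines with a free surface.

Our main step is an elliptic estimate which is uniform in $\ep$, and we use three known devices to prove it. Away from the shore we reflect repeatedly across the two walls, as Bao, Li and Yin \cite{BLY} did to bound gradients in the gap between two insulators. At the shore we use an energy inequality of Saint-Venant type, cf.\ \cite{T}. The resulting decay estimates are summed over dyadic scales as in Wang's proof \cite{W} of the Schauder estimates.

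\section{Setting of the problem and the main results}

Let $D\subset\mathbb{R}^2$ be a bounded connected open set with smooth boundary, not necessarily simply connected, and let $d=\dist(\cdot,\partial D)$. Let $b\in C^\infty(D)$ be positive. We assume that near each component of $\partial D$
\begin{equation}\label{depth}
b=c\,d^{\,a},\qquad a\ge1,
\end{equation}
where $c$ is smooth and positive up to $\partial D$. The constant $a$ may depend on the component, and $a_*$ denotes its largest value. We fix
\begin{equation}\label{alpha}
0<\alpha<1,\qquad\text{with }\alpha\le a-1\text{ for every exponent }a>1,
\end{equation}
and put $\theta=2\alpha/(4+2\alpha+a_*)$.

Write $x=(x',x_3)$, $u=(u',u_3)$ and $\nabla'=(\partial_1,\partial_2)$. With $x_3$ measured downward, the fluid occupies
$$
\Om=\{x\in\mathbb{R}^3 : x'\in D,\ 0<x_3<\ep b(x')\}.
$$
Its \emph{walls} are the lid $x_3=0$ and the bottom $x_3=\ep b$, and $\nu$ is their normal. The rigid lid Euler equations are
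\begin{equation}\label{euler}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=0,\quad \dv u=0&&\text{in }\Om,\\
&u\cdot\nu=0&&\text{on the walls},
\end{aligned}\right.
\end{equation}
and the lake equations are
\begin{equation}\label{lake}
\partial_tv+v\cdot\nabla v+\nabla p=0,\qquad \dv(bv)=0\qquad\text{in }D.
\end{equation}

H\"older norms are taken in the original variables, with no vertical rescaling. All $L^2$ norms are normalized:
$$
\|f\|_Q=\Big(\frac1{|Q|}\int_Q|f|^2\Big)^{1/2},\qquad
\|v\|_b=\Big(\frac{\int_Db|v|^2}{\int_Db}\Big)^{1/2}=\|(v,0)\|_{\Om}.
$$
Denote
\begin{align*}
\X_\ep&=\{u\in\Ca(\overline\Om;\mathbb{R}^3):\dv u=0,\ u\cdot\nu=0\text{ on the walls}\},\\
\X_0&=\{v\in\Ca(\overline D;\mathbb{R}^2):\dv(bv)=0\}.
\end{align*}
A \emph{solution} of (\ref{euler}) on $[0,T]$ is a bounded map $u:[0,T]\to\X_\ep$, continuous into $C^1$, such that for every $t$
\begin{equation}\label{mom}
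u(t)-u(0)+\int_0^tu\cdot\nabla u\,ds\quad\text{is a gradient.}
\end{equation}
Solutions of (\ref{lake}) are defined in the same way, with $\X_0$ in place of $\X_\ep$. Let $\PP$ be the orthogonal projection of $L^2(\Om;\mathbb{R}^3)$ onto the orthogonal complement of $\nabla H^1(\Om)$.

We always assume $0<\ep\le\ep_0$. Unless otherwise stated, $\ep_0$ and the constants $C$ depend only on $D$, $b$ and $\alpha$. Our main result is the following.

\begin{thm}\label{thm:limit}
Let $v$ be a solution of (\ref{lake}) on $[0,T]$ with $v(0)=v_0$, and let $M\ge1$. There are $\sigma_*,C_*>0$, depending only on $D,b,\alpha,T,M$ and $\sup_t\|v\|_{\Ca}$, with the following property. If $u_0\in\X_\ep$ and
$$
\|u_0\|_{\Ca}\le M,\qquad \sigma:=\ep+\|u_0-(v_0,0)\|_{\Om}\le\sigma_*,
$$
then (\ref{euler}) has a unique solution $u$ on $[0,T]$ with $u(0)=u_0$. For $0\le t\le T$ it satisfies $\|u\|_{\Ca}\le C_*$ and
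\begin{gather}
\|u-(v,0)\|_{\Om}\le C_*\sigma,\label{rate1}\\
\|u-(v,0)\|_{L^\infty}+\|\nabla'(u-(v,0))\|_{L^\infty}\le C_*\sigma^\theta.\label{rate2}
\end{gather}
If moreover $u_0=\PP(v_0,0)$, then
\begin{equation}\label{rate3}
\|u'-v\|_{\Om}\le C_*\ep^{1+\alpha}.
\end{equation}
\end{thm}

\begin{rem}
For any $v_0\in\X_0$ and $s\in\Ca(\overline D;\mathbb{R}^2)$, the data $u_0=\PP(v_0+x_3s,0)$ are bounded in $\X_\ep$ and have $\sigma=O(\ep)$, by Theorem \ref{thm:dc} and Lemma \ref{lem:lift} below. Thus the horizontal vorticity need not be small. The order $\ep$ in (\ref{rate1}) cannot be improved unless $\dv v\equiv0$, since (\ref{rate2}) gives $u_3=-x_3(\dv v+O(\sigma^\theta))$.
\end{rem}

The next theorem provides the solutions $v$.

\begin{thm}\label{thm:lake}
For every $v_0\in\X_0$, (\ref{lake}) has a unique local solution with $v(0)=v_0$. If the potential vorticity $b^{-1}\curl v_0$ is bounded, the solution is global, and
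$$
\|v(t)\|_{C^1}+\log\big(1+\|v(t)\|_{\Ca}\big)\le C'e^{C't},
$$
where $C'$ depends only on $D,b,\alpha$ and $v_0$.
\end{thm}

For the depths (\ref{depth}), this removes the assumption of \cite{AL} that the vorticity vanish near the shore. Some condition on the potential vorticity is to be expected. For $b=x_1$ on a half-plane, (\ref{lake}) is the axisymmetric Euler system without swirl, whose $\Ca$ solutions can blow up for small $\alpha$ \cite{E}. Together, the two theorems give long-time existence in three dimensions.

\begin{cor}\label{cor:life}
{\rm(i)} Let $v_0\in\X_0$ have bounded potential vorticity, and let $u_0,M,\sigma$ be as in Theorem \ref{thm:limit}. For small $\sigma$, the solution of (\ref{euler}) exists at least up to the time $c_0\log\log\log(1/\sigma)$, where $c_0>0$ depends only on $D,b,\alpha,M,v_0$.

{\rm(ii)} Given $M,T\ge1$, there is $\ep_*>0$ such that, for $\ep\le\ep_*$, (\ref{euler}) has a solution on $[0,T]$ for every $u_0\in\X_\ep$ with $\|u_0\|_{\Ca}\le M$ and $|(\curl u_0)_3|\le Mb$ on the lid.
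\end{cor}

Finally we state the elliptic estimate. For a function $f$ with modulus of continuity $\mu_f(r)=\sup_{|x-y|\le r}|f(x)-f(y)|$, denote
$$
|f|_*=\|f\|_{L^\infty}+\int_0^1\frac{\mu_f(r)}r\,dr.
$$
Splitting the integral at $r=(e+\|f\|_{C^\alpha})^{-1/\alpha}$, we see that
\begin{equation}\label{log}
|f|_*\le C+C\|f\|_{L^\infty}\log\big(e+\|f\|_{C^\alpha}\big).
\end{equation}

\begin{thm}\label{thm:dc}
Let $u\in L^2(\Om;\mathbb{R}^3)$ satisfy $\PP u=u$ and $\omega:=\curl u\in C^\alpha(\overline\Om)$. Then $u\in\X_\ep$, and
$$
\|u\|_{\Ca}\le C\big(\|u\|_{\Om}+\|\omega\|_{C^\alpha}\big),\qquad
\|u\|_{C^1}\le C\big(\|u\|_{\Om}+|\omega|_*\big),
$$
with $C$ independent of $\ep$.
\end{thm}

\begin{rem}
Condition (\ref{depth}) covers all power-law shores of finite slope. We do not treat $a<1$, where the bottom is vertical at the shoreline for every $\ep$.
\end{rem}

Theorem \ref{thm:dc} is proved in Section 2. In Section 3 we solve the Euler equations and prove Theorem \ref{thm:lake}, Theorem \ref{thm:limit} and Corollary \ref{cor:life}. A few elementary facts about $\Om$ are collected in the Appendix.

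\section{The div-curl problem in a thin basin}

Let $Q$ be the intersection of an open set $O\subset\mathbb{R}^3$ with $\Om$, or with one of the other domains between two walls considered below. A \emph{test function} on $Q$ is a function $\psi\in H^1(Q)$ which vanishes near $\partial O$. We say that $W\in L^2(Q;\mathbb{R}^3)$ is \emph{tangent} with $\dv W=G$ if $\int_Q(W\cdot\nabla\psi+G\psi)=0$ for all test functions. For $C^1$ fields this has the classical meaning, by Lemma \ref{lem:app}(2). We consider the system
\begin{equation}\label{sys}
W\text{ is tangent},\qquad\dv W=G,\qquad\curl(BW)=\Xi\qquad\text{in }Q,
\end{equation}
where $B$ is a symmetric positive definite matrix function. With $f=(G,\Xi)\in C^\alpha(\overline Q)$ we put
\begin{equation}\label{NK}
N=\|W\|_Q+|f|_*,\qquad K=\|W\|_Q+\|f\|_{C^\alpha},
\end{equation}
so that $N\le CK$. A change of variables $\Phi$, with $J=\nabla\Phi$ and $\det J>0$, preserves the form of (\ref{sys}). It replaces $W,B,G,\Xi$ by
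\begin{equation}\label{change}
(\det J)J^{-1}W\circ\Phi,\quad\frac{J^T(B\circ\Phi)J}{\det J},\quad(\det J)\,G\circ\Phi,\quad(\det J)J^{-1}\Xi\circ\Phi.
\end{equation}
If $\Phi$ and $\Phi^{-1}$ are bounded in $C^3$, then $N$ and $K$ change by bounded factors.

\subsection{A pointwise estimate}

We use two model domains:
\begin{align*}
\text{(slab)}\quad&\mathcal M=\{t_-<y_3<t_+\},&&t_-\le0\le t_+,\\
\text{(shore)}\quad&\mathcal M=\{y_1>0,\ 0<y_3<\kappa y_1^a\},&&0<\kappa\le\frac1{2a+12},
\end{align*}
where $a=1$ or $a\ge1+\alpha$. Let $Q_r=\mathcal M\cap(-r,r)^3$ for $0<r\le1$. In this subsection all constants are independent of $t_\pm$ and $\kappa$. Note that $|Q_r|\le C|Q_{r/2}|$.

\begin{prop}\label{prop:point}
Let $0<R\le1$, and let $W$ solve (\ref{sys}) in $Q_R$. Suppose that
$$
|\nabla B(0)|\le C_0,\qquad|B(y)-I-y\cdot\nabla B(0)|\le C_0|y|^2.
$$
Then there is a field $V$, which is affine for the slab and tangent for the shore, such that
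\begin{gather}
\|V\|_{\Ca(Q_R)}\le CN,\qquad\dv V(0)=G(0),\qquad\curl(BV)(0)=\Xi(0),\label{V1}\\
\|W-V\|_{Q_r}\le Cr\min\{N,Kr^\alpha\}\qquad\text{for }0<r\le R.\label{V2}
\end{gather}
Here $C$ depends only on $a,\alpha,R$ and $C_0$.
\end{prop}

The proof needs two lemmas. Let $\mathcal H(r)$ be the space of tangent fields in $L^2(Q_r)$ with zero divergence and zero curl. Since $Q_r$ is simply connected, these are the gradients of harmonic functions satisfying the Neumann condition on the walls.

\begin{lem}\label{lem:decay}
For every $h\in\mathcal H(r)$ there is an affine field $P$, with $\dv P=0$ and $\curl P=0$, such that
$$
|P(0)|+r|\nabla P|\le C\|h\|_{Q_r},\qquad
\|h-P\|_{Q_\rho}\le C\Big(\frac\rho r\Big)^2\|h\|_{Q_r}\quad(0<\rho\le r).
$$
For the shore, $P$ is tangent.
\end{lem}

\begin{proof}
Dilation by $1/r$ takes a slab to a slab and replaces $\kappa$ by $\kappa r^{a-1}\le\kappa$. So we may assume $r=1$ and $\|h\|_{Q_1}=1$, and we need only consider $\rho\le\frac12$. Write $h=\nabla\phi$.

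\emph{The slab.} We use the reflection of \cite[Lemma 3.1]{BLY}. Let $\tau=t_+-t_-$, and let $\pi:\mathbb{R}\to[t_-,t_+]$ be the $2\tau$-periodic function which is the identity on $[t_-,t_+]$ and is even about $t_\pm$. Since $|\pi(s)|\le|s|$, the function $\tilde\phi(y)=\phi(y',\pi(y_3))$ is defined on the cube $(-1,1)^3$. It is harmonic there by the Neumann condition. Each point of $Q_1$ has at most $2+2/\tau$ preimages in the cube, and $|Q_1|\le4\min\{2,\tau\}$. Hence the mean of $|\nabla\tilde\phi|^2$ over the cube is at most $3$. By the interior estimates for harmonic functions, we may take for $P$ the first order Taylor polynomial of $\nabla\tilde\phi$ at $0$.

\emph{The shore.} Let $\Sigma_t=\{(y_1,y_3):0<y_1<t,\ 0<y_3<\kappa y_1^a\}$, let $\Gamma_t$ be its side $y_1=t$, and let $\nabla_\perp,\Delta_\perp$ act in $(y_1,y_3)$. If $\bar\psi_t$ is the mean of $\psi$ over $\Gamma_t$, then
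\begin{equation}\label{poinc}
\|\psi-\bar\psi_t\|_{\Sigma_t}\le Ct\|\nabla_\perp\psi\|_{\Sigma_t}.
\end{equation}
For $\kappa=t=1$ this follows from Hardy's inequality along the curves $y_3=sy_1^a$, $0<s<1$, and the trace inequality on $\Gamma_1$. The general case follows by scaling the two variables separately, since $\kappa t^a\le t$.

\emph{Claim.} Let $-\frac{a+1}2\le m\le1$. Suppose that $\Delta_\perp\psi=g$ in $\Sigma_{1/2}$, with the Neumann condition on the walls, that $\|\nabla_\perp\psi\|_{\Sigma_{1/2}}\le1$, and that $\|g\|_{\Sigma_t}\le t^m$ for $t\le\frac12$. Then $\|\nabla_\perp\psi\|_{\Sigma_t}\le Ct^{m+1}$ for $t\le\frac12$.

To see this, let $\mathcal E(t)=\int_{\Sigma_t}|\nabla_\perp\psi|^2$. By Green's formula, Poincar\'e's inequality on $\Gamma_t$ and (\ref{poinc}), for almost every $t$,
$$
\mathcal E=\int_{\Gamma_t}(\psi-\bar\psi_t)\partial_1\psi-\int_{\Sigma_t}g(\psi-\bar\psi_t)
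\le\kappa t\,\mathcal E'+\frac12\mathcal E+Ct^2\int_{\Sigma_t}g^2.
$$
Put $n=2m+a+3$. Then $2\kappa\le1/(n+1)$, so that $\mathcal E\le t\mathcal E'/(n+1)+C\kappa t^n$. In other words, $(t^{-n-1}\mathcal E)'\ge-C\kappa t^{-2}$. Integrating from $t$ to $\frac12$ gives $\mathcal E(t)\le C\kappa t^n$. As $|\Sigma_t|=\kappa t^{a+1}/(a+1)$, the claim follows.

Now let $\phi_k=\partial_2^k\phi$. The domain $\mathcal M$ is invariant under translations in $y_2$. Difference quotients and Caccioppoli's inequality, with cut-off functions of $y'$, show that each $\phi_k$ solves the Neumann problem and that $\|\nabla\phi_k\|_{Q_{3/4}}\le C_k$. By Sobolev's inequality in $y_2$, on every cross-section with $|y_2|\le\frac12$ we have
$$
\|\nabla\phi_k\|_{\Sigma_{1/2}}\le C_k,\qquad\Delta_\perp\phi_k=-\phi_{k+2}\qquad(k\ge0),
$$
with the Neumann condition on the walls. In particular, the estimate
\begin{equation}\label{boot}
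\|\phi_k\|_{\Sigma_t}\le C_kt^m\qquad\text{for all }k\ge1,\ t\le\tfrac12,\ |y_2|\le\tfrac12
\end{equation}
holds with $m=-\frac{a+1}2$. Suppose that it holds for some $m\le0$. By the claim and (\ref{poinc}), $\phi_k$ differs from its mean over $\Sigma_t$ by at most $C_kt^{m+2}$ in the norm $\|\cdot\|_{\Sigma_t}$. Adding the differences of the means over dyadic values of $t$, we obtain (\ref{boot}) with $\min\{m+1,0\}$ in place of $m$.

After finitely many steps we reach $m=0$. The same argument then shows that, for $k\ge1$, the means converge uniformly as $t\to0$ to bounded functions $\gamma_k(y_2)$, and
$$
\|\phi_k-\gamma_k(y_2)\|_{\Sigma_t}\le C_kt^2,\qquad\gamma_k'=\gamma_{k+1}.
$$
The function $q=(y_1^2+ay_3^2)/(2+2a)$ satisfies $\Delta q=1$, and $\nabla q$ is tangent to both walls. We apply the claim with $m=1$ to $\psi=\phi+\gamma_2(y_2)q$, for which $g=\gamma_2-\phi_2$. This gives $\|\nabla_\perp\phi+\gamma_2(y_2)\nabla_\perp q\|_{\Sigma_t}\le Ct^2$. Therefore
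$$
P=\big(\gamma_1(0)+\gamma_2(0)y_2\big)e_2-\gamma_2(0)\nabla q
$$
has the required properties.
\end{proof}

\begin{lem}\label{lem:approx}
Let $W,F\in L^2(Q_r)$. Suppose that $W$ is tangent, $\dv W=G$ and $\curl(W+F)=\Xi$, where $G$ and $\Xi$ are bounded and continuous. Then there is $h\in\mathcal H(r)$ with
$$
\|W-h\|_{Q_r}\le C\|F\|_{Q_r}+Cr\sup_{Q_r}(|G|+|\Xi|).
$$
\end{lem}

\begin{proof}
Let $\Theta_s=\mathrm{diag}(s,s,s^a)$, where we take $a=1$ for the slab. Then $\Theta_sQ_r\subset Q_r$ for $0<s\le1$. Since $\dv\Xi=0$, the homotopy formula of the Poincar\'e lemma shows that
$$
F_0(y)=\int_0^1\Theta_s\big[\Xi(\Theta_sy)\times(\partial_s\Theta_s)y\big]\,ds
$$
satisfies $\curl F_0=\Xi$. (For continuous $\Xi$, mollify, integrate over $[s_0,1]$, and let $s_0\to0$ last.) Clearly $|F_0|\le Cr\sup|\Xi|$.

Let $F_1$ be the orthogonal projection of $W+F-F_0$ onto the closure of the gradients of test functions. Then $h=W+F-F_0-F_1$ belongs to $\mathcal H(r)$. Test functions vanish near $y_2=\pm r$, so $\|\psi\|_{Q_r}\le2r\|\partial_2\psi\|_{Q_r}$. Since $\int W\cdot\nabla\psi=-\int G\psi$, we get $\|F_1\|_{Q_r}\le\|F-F_0\|_{Q_r}+2r\sup|G|$.
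\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:point}]
Let $r_k=2^{-k}R$, and write $\|\cdot\|_k$ for $\|\cdot\|_{Q_{r_k}}$. It suffices to prove (\ref{V2}) for $r=r_k$. We use the following construction twice. Given a field $U$ and fields $h_k\in\mathcal H(r_k)$, put $h_{-1}=0$ and
$$
E_k=\|U-h_k\|_k,\qquad\delta_k=\|h_k-h_{k-1}\|_k.
$$
Then $\delta_0\le\|U\|_0+E_0$, and $\delta_k\le E_k+CE_{k-1}$ for $k\ge1$. Let $P_k$ be the affine field given by Lemma \ref{lem:decay} for $h_k-h_{k-1}\in\mathcal H(r_k)$. We have
\begin{equation}\label{sum}
|P_k(0)|+r_k|\nabla P_k|\le C\delta_k,\qquad
\Big\|U-\sum_{j\le k}P_j\Big\|_k\le E_k+C\sum_{j\le k}\Big(\frac{r_k}{r_j}\Big)^2\delta_j.
\end{equation}

\emph{Step 1.} Let $N_0=\|W\|_0+\|f\|_{L^\infty}$. Take $U=W$, and choose $h_k$ by Lemma \ref{lem:approx} with $F=(B-I)W$. Then $E_k\le Cr_k(N_0+\|W\|_k)$. Using (\ref{sum}) and $\|W\|_k\le C\|W\|_{k-1}$, we get
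$$
\|W\|_k\le CN_0+C\sum_{j<k}r_j\|W\|_j.
$$
Since $\sum r_j\le2$, the discrete Gronwall inequality gives $\|W\|_k\le CN_0$. Hence $E_k+\delta_k\le CN_0r_k$. By (\ref{sum}) again, the vector $w_0=\sum_jP_j(0)$ satisfies
\begin{equation}\label{w0}
|w_0|\le CN_0,\qquad\|W-w_0\|_k\le CN_0(k+1)r_k.
\end{equation}

\emph{Step 2.} Let $\ell(y)=(y\cdot\nabla B(0))w_0$. By (\ref{w0}),
$$
BW=W+\ell+F,\qquad\text{where }\|F\|_k\le CN_0r_k^{1+\alpha}.
$$
Consider the four fields
$$
-y_3e_2,\qquad(y_3-\kappa y_1^a)e_1,\qquad y_1e_2,\qquad y_2e_2,
$$
where the term $\kappa y_1^a$ is omitted for the slab. They are tangent, and they are bounded in $\Ca(Q_1)$ because $a=1$ or $a\ge1+\alpha$. Their curls are $e_1,e_2,e_3,0$, and the last one has divergence $1$. So some linear combination $Z$ of them satisfies
$$
\curl Z=\Xi(0)-\curl\ell,\qquad\dv Z(0)=G(0),\qquad\|Z\|_{\Ca}\le CN_0.
$$

We now repeat the construction with $U=W-Z$. This field is tangent, $\dv U=G-\dv Z$, and $\curl(U+F)=\Xi-\Xi(0)$. Lemma \ref{lem:approx} gives new fields $h_k$ with
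$$
E_k\le Cr_k\big(\mu_f(2r_k)+N_0r_k^\alpha\big).
$$
Thus $\eta_k=(E_k+\delta_k)/r_k$ satisfies $\sum_k\eta_k\le CN$ and $\eta_k\le CKr_k^\alpha$. Define $V=Z+\sum_jP_j$, with the new $P_j$. By (\ref{sum}) we have $\|V\|_{\Ca}\le CN$ and
$$
\|W-V\|_k\le Cr_k\Big(\sum_{j\le k}\frac{r_k}{r_j}\eta_j+\sum_{j>k}\eta_j\Big)\le Cr_k\min\{N,Kr_k^\alpha\}.
$$
Comparing with (\ref{w0}), we see that $V(0)=w_0$. The $P_j$ have zero divergence and zero curl, so $\dv V(0)=G(0)$ and $\curl(BV)(0)=\curl Z+\curl\ell=\Xi(0)$. By construction, $V$ is affine for the slab and tangent for the shore.
\end{proof}

\subsection{The estimate away from the shore}

Let $0<\tau\le1$, and let $\beta$ be a function on $\{|x'|\le2\}$ with $\beta\ge1/C_0$ and $\|\beta\|_{C^3}\le C_0$. Denote $S_\rho=\{|x'|<\rho,\ 0<x_3<\tau\beta(x')\}$.

\begin{lem}\label{lem:column}
Let $u$ solve (\ref{sys}) in $S_2$ with $B=I$, and let $N,K$ be given by (\ref{NK}). Then
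$$
\|u\|_{C^1(S_1)}\le CN,\qquad\|u\|_{\Ca(S_1)}\le CK,
$$
where $C$ depends only on $\alpha$ and $C_0$.
\end{lem}

\begin{proof}
The map $\Phi(y)=(y',\beta(y')y_3)$ turns $u$ into a solution $W$ of (\ref{sys}) in $\{|y'|<2,\ 0<y_3<\tau\}$. The matrix $B$ is uniformly positive definite and bounded in $C^2$. Let $y$ be a point of this set with $|y'|<1$. By (\ref{change}), an affine change of variables of bounded distortion moves $y$ to $0$, turns $B(y)$ into $I$, and, after a rotation, keeps the slab horizontal. We apply Proposition \ref{prop:point} with a fixed small $R$ and change back. This gives an affine field $V_y$ with $|V_y(y)|+|\nabla V_y|\le CN$,
\begin{equation}\label{jet}
\dv V_y=G(y),\qquad\curl(BV_y)(y)=\Xi(y),
\end{equation}
and $\|W-V_y\|_{Q_r(y)}\le CKr^{1+\alpha}$ for $r\le1/C$. Here $Q_r(y)$ is the intersection of the slab with $y+(-r,r)^3$.

Let $z$ be another such point, with $r=|y-z|$ small, and put $U=V_y-V_z$. Then $\|U\|_{Q_r(y)}\le CKr^{1+\alpha}$. On any rectangular box, the maximum of an affine function is bounded by an absolute constant times its normalized $L^2$ norm. The box $Q_r(y)$ has horizontal sides $2r$, so
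\begin{equation}\label{hor}
|U(z)|+r|\nabla'U|\le CKr^{1+\alpha}.
\end{equation}
In particular, $|V_y(y)-V_z(z)|\le CKr$.

The height of the box may be much smaller than $r$, and we recover $\xi=\partial_3U$ from the equations instead. Subtracting (\ref{jet}) at $y$ and at $z$ and using (\ref{hor}), we get
$$
|\xi_3|+|e_3\times B(y)\xi|\le CKr^\alpha.
$$
Hence $\xi\cdot B(y)\xi\le CKr^\alpha|\xi|$, and so $|\nabla V_y-\nabla V_z|\le CKr^\alpha$.

By Lebesgue's theorem, $W(y)=V_y(y)$ almost everywhere. By (\ref{hor}), this representative is differentiable, with $\nabla W(y)=\nabla V_y$. Both estimates follow for $W$, and hence for $u$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dc}}

Choose $\ep_0\le1$ so that $4\ep_0b\le d$ in $D$ and $\ep_0c\le1/(2a+12)$ on $\partial D$. The field $u$ solves (\ref{sys}) in $\Om$ with $B=I$ and $f=(0,\omega)$. Let $N,K$ be given by (\ref{NK}). For $z\in D$ let $\rho=d(z)/4$, and consider the columns
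$$
T_j(z)=\{x\in\Om:|x'-z|<j\rho\},\qquad j=1,2.
$$
By Lemma \ref{lem:app}(4), it suffices to prove that
\begin{equation}\label{goal}
\|u\|_{C^1(T_1(z))}\le CN,\qquad[\nabla u]_{C^\alpha(T_1(z))}\le CK\qquad\text{for all }z\in D.
\end{equation}
The map $x\mapsto(z,0)+\rho x$ takes $S_j$ onto $T_j(z)$, where
$$
\tau=\frac{\ep b(z)}\rho\le1,\qquad\beta(x')=\frac{b(z+\rho x')}{b(z)}.
$$
By (\ref{depth}), $\beta$ satisfies the hypotheses of Lemma \ref{lem:column} uniformly in $z$. That lemma therefore gives (\ref{goal}) when $d(z)$ is bounded below.

Suppose now that $d(z)$ is small, and let $z_0$ be the point of $\partial D$ nearest to $z$. Let $\gamma$ parametrize $\partial D$ by arc length, with $\gamma(0)=z_0$. Let $\mathbf n$ be the inner normal, and orient $\gamma$ so that $(\mathbf n,\gamma')$ is a positive frame. Define $x=\Phi(y)$ by
$$
x'=\gamma(y_2)+y_1\mathbf n(y_2),\qquad x_3=\frac{c(x')}{c(z_0)}\,y_3.
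$$
This map does not depend on $\ep$, and $\nabla\Phi(0)$ is a rotation. It turns $u$ into a solution of (\ref{sys}) in the shore model, with $\kappa=\ep c(z_0)$, $B(0)=I$ and a fixed $R$.

Let $\widehat V$ be the field of Proposition \ref{prop:point}, transformed back by (\ref{change}). It is tangent, $\|\widehat V\|_{\Ca}\le CN$, and the divergence and curl of $u-\widehat V$ vanish at $(z_0,0)$. The column $T_2(z)$ is contained in $\Phi(Q_{8\rho})$, and both sets have volume comparable to $\ep\rho^{a+2}$. Consequently the field
$$
\tilde u(x)=\rho^{-1}(u-\widehat V)\big((z,0)+\rho x\big),\qquad x\in S_2,
$$
is tangent, and $\tilde f=(\dv\tilde u,\curl\tilde u)$ satisfies
$$
\|\tilde u\|_{S_2}+|\tilde f|_*\le CN,\qquad\|\tilde u\|_{S_2}+\|\tilde f\|_{C^\alpha}\le CK\rho^\alpha.
$$
Applying Lemma \ref{lem:column} to $\tilde u$, scaling back and adding $\widehat V$, we obtain (\ref{goal}). \hfill$\square$

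\section{The shallow water limit}

\subsection{The Euler equations in $\Om$}

\begin{prop}\label{prop:euler}
Let $u_0\in\X_\ep$ and $\|u_0\|_{\Ca}\le M$. Then (\ref{euler}) has a unique solution on $[0,1/(CM)]$ with $u(0)=u_0$. For every solution, $\omega=\curl u$ satisfies
\begin{equation}\label{vort}
\dot\omega=\omega\cdot\nabla u\qquad\text{along trajectories},
\end{equation}
and
\begin{equation}\label{growth}
\|u(t)\|_{\Ca}\le C\|u_0\|_{\Ca}\exp\Big(C\int_0^t\|\nabla u\|_{L^\infty}\,ds\Big).
\end{equation}
In particular, a solution can be continued as long as $\nabla u$ stays bounded.
\end{prop}

\begin{proof}
We use Weber's formula, as in \cite{C}. Let $\mathcal K$ be the closed convex subset of $C([0,1/R];C^1(\overline\Om))$ defined by $w(t)\in\X_\ep$ and $\|w(t)\|_{\Ca}\le R$. By Lemma \ref{lem:app}(1) and (3), the flow $Y_t$ of $w\in\mathcal K$ consists of volume preserving diffeomorphisms of $\Om$. By Gronwall's inequality, $Y_t$ and $A_t=Y_t^{-1}$ are bounded in $\Ca$, independently of $\ep$ and $R$. Put
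$$
m=\sum_j(u_{0,j}\circ A_t)\nabla A_{t,j},\qquad\mathcal Sw=\PP m.
$$
Then $\curl\mathcal Sw=\curl m=(\omega_0\cdot\nabla Y_t)\circ A_t$, where $\omega_0=\curl u_0$. Theorem \ref{thm:dc} gives $\|\mathcal Sw(t)\|_{\Ca}\le CM$. So $\mathcal S$ maps $\mathcal K$ into itself if $R=CM$.

The map $w\mapsto m$ is continuous for uniform convergence of $m$, and the fields $m$ are uniformly H\"older continuous in $t$. On bounded subsets of $\Ca$, the $L^2$ and $C^1$ topologies agree. Hence $\mathcal S$ is continuous and has relatively compact range. By Schauder's theorem it has a fixed point $u$.

Let $D_t=\partial_t+u\cdot\nabla$ and $\mathcal Lm=\partial_tm+\sum_j\big(\partial_j(u_jm)+m_j\nabla u_j\big)$. For $\phi$ continuous in $t$ with values in $C^1$, we have $\mathcal L\nabla\phi=\nabla D_t\phi$ in the sense of distributions. Since $D_tA=0$, it follows that $\mathcal Lm=0$. Writing $u=m-\nabla\phi$, we get
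$$
\partial_tu+u\cdot\nabla u=-\nabla\big(\tfrac12|u|^2+D_t\phi\big).
$$
Thus $u$ is a solution, and the formula for its curl gives (\ref{vort}).

By (\ref{mom}), every solution satisfies $\partial_tu=-\PP(u\cdot\nabla u)$ in $L^2$. The usual energy argument then gives uniqueness and conservation of $\|u\|_{\Om}$. By uniqueness, (\ref{vort}) holds for every solution. Following two trajectories and using (\ref{vort}), we find
$$
\|\omega(t)\|_{C^\alpha}\le\|\omega_0\|_{C^\alpha}+C\int_0^t\big(\|\nabla u\|_{L^\infty}\|\omega\|_{C^\alpha}+\|\omega\|_{L^\infty}[\nabla u]_{C^\alpha}\big)\,ds.
$$
Now (\ref{growth}) follows from Theorem \ref{thm:dc} and Gronwall's inequality.
\end{proof}

\subsection{The lake equations}

Let $\mathcal G$ be the closure of $\nabla C^1(\overline D)$ in $L^2(b\,dx')$, and let $\Pi$ be the orthogonal projection onto $\mathcal G$. Since $b=0$ on $\partial D$, we have $\Pi v=0$ for $v\in\X_0$. The next two lemmas pass between three and two dimensions.

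\begin{lem}\label{lem:trace}
For $u\in\X_\ep$, the lid velocity $z=u'(\cdot,0)$ satisfies
$$
|\dv(bz)|\le C\ep^\alpha\|u\|_{\Ca},\qquad\|\Pi z\|_b\le\sup_{\Om}|u'-z|.
$$
If $u$ is a solution of (\ref{euler}), then $z$ satisfies (\ref{mom}) in $D$.
\end{lem}

\begin{proof}
The boundary conditions give
$$
u'(x',\ep b)\cdot\nabla b=\frac1\ep u_3(x',\ep b)=-\frac1\ep\int_0^{\ep b}\nabla'\cdot u'\,dx_3,
$$
which implies the first estimate. Testing $u$ with functions of $x'$ alone shows that the depth average of $u'$ is orthogonal to $\mathcal G$. This implies the second estimate. For the last assertion, restrict (\ref{mom}) to the lid, where $u_3=0$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $v\in\X_0$ and $\zeta=\curl v$. Then $\PP(v,0)\in\X_\ep$,
$$
\|\PP(v,0)\|_{\Ca}\le C\|v\|_{\Ca},\qquad\|\PP(v,0)-(v,0)\|_{\Om}\le C\ep\|v\|_b,
$$
and
\begin{equation}\label{2d}
\|v\|_{\Ca}\le C\big(\|v\|_b+\|\zeta\|_{C^\alpha}\big),\qquad\|v\|_{C^1}\le C\big(\|v\|_b+|\zeta|_*\big).
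\end{equation}
\end{lem}

\begin{proof}
The field $\PP(v,0)$ has curl $\zeta e_3$. By Theorem \ref{thm:dc}, it lies in $\X_\ep$ and its norms are bounded by the right-hand sides of (\ref{2d}). The field $\hat v=(v,\ x_3\,v\cdot\nabla b/b)$ is divergence free and tangent to the walls, so $\PP\hat v=\hat v$ by Lemma \ref{lem:app}(2). Since $\nabla b$ is bounded, $|\hat v-(v,0)|\le C\ep|v|$, and the second estimate follows. By (\ref{interp}), the lid velocity of $\PP(v,0)$ therefore tends to $v$ in $C^1$ as $\ep\to0$. This proves (\ref{2d}).
\end{proof}

By Lemma \ref{lem:trace}, the lid velocity satisfies the momentum equation of (\ref{lake}) exactly, and only the constraint is perturbed. We show next that (\ref{lake}) is stable under such perturbations, with no loss of derivatives.

\begin{lem}\label{lem:stab}
Let $v$ solve (\ref{lake}) on $[0,T]$, and let $z\in C([0,T];C^1(\overline D))$ satisfy (\ref{mom}). Suppose that $|\nabla v|\le L$, $|\nabla z|\le L$ and $\|\Pi z\|_b\le\eta$ on $[0,T]$. Then
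$$
\|z(t)-v(t)\|_b\le e^{3Lt}\big(\dist(z(0)-v(0),\mathcal G)+\eta\big).
$$
\end{lem}

\begin{proof}
Put $w=z-v$ and $\lambda(t)=\dist(w(t),\mathcal G)$, so that $\|w\|_b\le\lambda+\eta$. Fix $t$. By (\ref{mom}), modulo $\mathcal G$,
$$
w(t+s)=w-s\,(v\cdot\nabla w+w\cdot\nabla z)+o(s),
$$
where the right-hand side is evaluated at time $t$. Let $Y_s$ be the flow of the autonomous field $-v(t)$, and let $Y_s^*w=(\nabla Y_s)^T\,w\circ Y_s$. Then
$$
Y_s^*w=w-s\Big(v\cdot\nabla w+\sum_jw_j\nabla v_j\Big)+o(s).
$$
The flow preserves $D$ and the measure $b\,dx'$. Thus $Y_s^*$ has norm at most $e^{Ls}$ on $L^2(b\,dx')$ for $s>0$, and it maps $\mathcal G$ into $\mathcal G$. Hence
$$
\lambda(t+s)\le e^{Ls}\lambda(t)+2Ls\|w\|_b+o(s).
$$
So the upper right derivative of the continuous function $\lambda+\eta$ is at most $3L(\lambda+\eta)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lake}]
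Uniqueness is the case $\eta=0$ of Lemma \ref{lem:stab}. For existence, let $u^\ep$ solve (\ref{euler}) with data $\PP(v_0,0)$. By Proposition \ref{prop:euler} and Lemma \ref{lem:lift}, the $u^\ep$ are uniformly bounded in $\Ca$ on a time interval whose length depends only on a bound for $\|v_0\|_{\Ca}$. Then $\|\partial_tu^\ep\|_{\Om}$ is bounded as well, so the lid velocities satisfy $\|z^\ep(t)-z^\ep(s)\|_b=O(|t-s|+\ep)$. By (\ref{interp}) and the Arzel\`a--Ascoli argument, a subsequence of $z^\ep$ converges in $C^1(\overline D)$, uniformly in $t$, as $\ep\to0$. By Lemmas \ref{lem:trace} and \ref{lem:lift}, the limit $v$ solves (\ref{lake}) with $v(0)=v_0$.

For any solution, $\partial_tv=-(I-\Pi)(v\cdot\nabla v)$, so $\|v\|_b$ is conserved. Taking the curl of (\ref{mom}) gives $\partial_t\zeta+\dv(\zeta v)=0$ for $\zeta=\curl v$. Along trajectories, therefore, $\dot\zeta=-\zeta\dv v$ and $\zeta/b$ is constant. Let $k(t)=e+\|v\|_b+\|\zeta\|_{C^\alpha}$. Arguing as for (\ref{growth}) and using (\ref{2d}), we get
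$$
k(t)\le k(0)+C\int_0^t\|v\|_{C^1}\,k\,ds.
$$
If $\zeta(0)/b$ is bounded, then $\|\zeta\|_{L^\infty}$ is bounded uniformly in time. By (\ref{2d}) and (\ref{log}), $\|v\|_{C^1}\le C'\log k$. It follows that $\log k\le C'e^{C't}$. This gives the stated bounds, and the solution is global.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}

Put
$$
\Lambda=1+\sup_{[0,T]}\|v\|_{C^1},\qquad L=C_1M\Lambda e^{C_1\Lambda T},
$$
where $C_1\ge1$ will be fixed below. Suppose that $u$ exists on $[0,T']\subset[0,T]$ and that $\|\nabla u\|_{L^\infty}\le2L$ there. We will show that $\|\nabla u\|_{L^\infty}\le L$ on $[0,T']$ if $\sigma$ is small. Since $\|\nabla u\|_{L^\infty}$ is continuous in $t$ and initially at most $L$, Proposition \ref{prop:euler} then allows us to take $T'=T$.

Let $z$ be the lid velocity of $u$, and let $\eta$ be the supremum of $|u'-z|$ over $[0,T']\times\Om$. Then $\eta+|u_3|\le CL\ep$ and $\|z(0)-v_0\|_b\le\sigma+\eta$. By Lemma \ref{lem:trace}, Lemma \ref{lem:stab} and (\ref{growth}),
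\begin{equation}\label{H}
\|z-v\|_b\le H\sigma,\qquad\|u\|_{\Ca}+\|v\|_{\Ca}\le H,
\end{equation}
where $H=CLe^{CLT}+\sup_{[0,T]}\|v\|_{\Ca}$. Hence $\|z-v\|_{C^1}\le CH\sigma^\theta$ by (\ref{interp}). On the lid, $u_3=0$ and $\nabla'u_3=0$. Along vertical segments, $u$ and $\nabla u$ vary by at most $CH\ep^\alpha$. Since $\ep^\alpha\le\sigma^\theta$, we obtain
\begin{equation}\label{close}
|u-(v,0)|+|\nabla'(u-(v,0))|\le C_2H\sigma^\theta\qquad\text{in }\Om.
\end{equation}
From now on we assume that
\begin{equation}\label{small}
C_2H\sigma^\theta\le1,
\end{equation}
which defines $\sigma_*$. Since $\partial_3u_3=-\nabla'\cdot u'$, (\ref{close}) gives
\begin{equation}\label{entries}
|\nabla'u|+|\partial_3u_3|+|\omega_3|\le C\Lambda,\qquad|\partial_3u'|\le|\omega|+1.
\end{equation}
The only part of $\nabla u$ not controlled by $v$ is the shear $\partial_3u'$. In the stretching term it is multiplied by $\omega_3$, which is controlled by $v$. Thus
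$$
|\omega\cdot\nabla u|\le|\omega'||\nabla'u|+|\omega_3||\partial_3u_3|+|\omega_3||\partial_3u'|\le C\Lambda(1+|\omega|).
$$
By (\ref{vort}), $1+|\omega|\le CMe^{C\Lambda T}$. By (\ref{entries}), $|\nabla u|\le CM\Lambda e^{C\Lambda T}$. The constants here do not depend on $C_1$. So $\|\nabla u\|_{L^\infty}\le L$ for a suitable $C_1$ depending only on $D,b,\alpha$.

Therefore $u$ exists on $[0,T]$. The $\Ca$ bound, (\ref{rate1}) and (\ref{rate2}) follow from (\ref{H}) and (\ref{close}).

Finally let $u_0=\PP(v_0,0)$, so that $\omega'=0$ initially. On the lid we have $|\partial_3u'|=|\omega'|$, and (\ref{vort}) gives $|\dot\omega'|\le CL|\omega'|$ along trajectories in the lid. Hence $\partial_3u'=0$ on the lid at all times, and so $\eta\le CH\ep^{1+\alpha}$. Moreover $u_0-(v_0,0)$ is a gradient, so $z(0)-v_0\in\mathcal G$. Lemma \ref{lem:stab} now gives $\|z-v\|_b\le e^{6LT}\eta$, which proves (\ref{rate3}). \hfill$\square$

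\begin{proof}[Proof of Corollary \ref{cor:life}]
(i) Let $T\ge1$. By Theorem \ref{thm:lake}, the quantities in the preceding proof satisfy
$$
\Lambda\le\exp(C'T),\qquad L\le\exp\exp(C'T),\qquad H\le\exp\exp\exp(C'T),
$$
where $C'$ now also depends on $M$. So (\ref{small}) holds for $T=\frac1{2C'}\log\log\log(1/\sigma)$ when $\sigma$ is small.

(ii) Otherwise there are $\ep_n\to0$ and admissible data $u_0^n$ with no solution on $[0,T]$. Along a subsequence, their lid velocities converge in $C^1(\overline D)$ to a field $v_0$. By Lemma \ref{lem:trace}, $v_0\in\X_0$. Also $|\curl v_0|\le Mb$ and $\|u_0^n-(v_0,0)\|_{\Omega_{\ep_n}}\to0$. This contradicts Theorems \ref{thm:lake} and \ref{thm:limit}.
\end{proof}

\section{Appendix}
{\large\bf Elementary properties of the basin}

\begin{lem}\label{lem:app}
\begin{enumerate}
\item[(1)] Any two points $x,y\in\Om$ are joined in $\Om$ by a path of length at most $C|x-y|$. Hence a bound on the gradient gives a Lipschitz bound, uniformly in $\ep$.
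\item[(2)] Let $W$ be bounded, with bounded divergence, and $C^1$ up to the walls away from the shoreline. Then $W$ is tangent in the sense of Section 2 if and only if $W\cdot\nu=0$ on the walls.
\item[(3)] Under the flow of a field which is bounded in $\X_\ep$ and continuous in time, $\Om$ and the lid are invariant. The same holds for $\X_0$ and $D$.
\item[(4)] If $[f]_{C^\alpha(T_1(z))}\le1$ for all $z\in D$, then $[f]_{C^\alpha(\Om)}\le C$.
\item[(5)] For $w\in\Ca(\overline D)$,
\begin{equation}\label{interp}
\|w\|_{C^1}\le C\|w\|_b^\theta\,\|w\|_{\Ca}^{1-\theta}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Join $x'$ to $y'$ in $D$ by a path of length at most $C|x'-y'|$. Lift it to $\Om$, keeping $x_3/b$ constant, and finish with a vertical segment. The bound on the length holds because $b$ is Lipschitz.

(2) For test functions vanishing near the shoreline, this is the divergence theorem. By truncation, it remains to treat bounded test functions. Multiply by a cut-off function which vanishes for $d<s$ and equals $1$ for $d>2s$. The term containing the gradient of the cut-off is $O(s^{-1}s^{a+1})$, which tends to $0$ with $s$.

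(3) For $u\in\X_\ep$, the boundary conditions give
$$
|u_3|\le\|\nabla u\|_{L^\infty}x_3,\qquad|\ep u'\cdot\nabla b-u_3|\le C\|\nabla u\|_{L^\infty}(\ep b-x_3).
$$
Together these imply $|u'\cdot\nabla b|\le C\|\nabla u\|_{L^\infty}b$. So along a trajectory none of $b$, $x_3$, $\ep b-x_3$ can reach or leave the value $0$ in finite time. For $v\in\X_0$, use $v\cdot\nabla b=-b\dv v$.

(4) First let $x,y$ lie on the lid. Move both points inward along the normal by a distance comparable to $|x-y|$, in steps of geometrically increasing length. The end points are joined by a bounded number of the discs $\{|x'-z|<d(z)/4\}$. Summing the increments gives $|f(x)-f(y)|\le C|x-y|^\alpha$ for nearby points, and hence on the whole lid. Now let $x,y\in\Om$. Either they lie in a common column $T_1(z)$, or $d(x'),d(y')\le4|x-y|$. In the second case $x_3,y_3\le|x-y|$, and we compare $x$ and $y$ with their projections on the lid.

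(5) For small $r$, every $x\in\overline D$ is within distance $Cr$ of a disc of radius $r$ in $D$ on which $b\ge r^{a_*}/C$. Comparing $w$ on this disc with its first order Taylor polynomial at $x$, we get
$$
|w(x)|+r|\nabla w(x)|\le Cr^{-1-a_*/2}\|w\|_b+Cr^{1+\alpha}\|w\|_{\Ca}.
$$
Divide by $r$ and optimize in $r$.
\end{proof}

\end{document}
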